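\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\K}{\mathrm K}
\newcommand{\A}{\mathrm A}
\newcommand{\NK}{\mathrm{NK}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\C}{\mathrm C}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Hom}{\operatorname{Hom}}
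\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[Denominators in Goodwillie's theorem]{Denominators in Goodwillie's theorem and the Nil-terms of $\A$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Goodwillie's rational isomorphism between the relative $\K$-theory and the cyclic homology of a nilpotent ideal has bounded denominators, and that its inverse does too. The bound is explicit, depends only on the degree and the order of nilpotence, and holds for all rings and at all primes simultaneously. We prove similar results for Corti\~nas's theorem on excision and for Waldhausen's $\A$-theory. We then determine, up to groups of finite exponent, the Nil-terms $\NA_n(Y)$ of every space $Y$ of finite type with finite fundamental group. Their torsion has finite exponent exactly when Connes' periodicity operator vanishes on a rational equivariant homology group of the free loop space. This is the case for simply connected formal spaces, but not for a certain simply connected closed manifold $M$ of dimension $64$. In particular, a homotopy group of the stable pseudoisotopy space of $M\times S^1$ has torsion of unbounded order.
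\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Many rational calculations in algebraic $\K$-theory rest on theorems of Goodwillie and Corti\~nas, which identify relative $\K$-groups with cyclic homology after tensoring with $\Q$. The groups involved are usually not finitely generated, so these theorems say nothing about the orders of torsion elements. The main result of this paper is that the two sides differ only by groups of universally bounded exponent. This allows us to decide when the torsion in the Nil-terms of the algebraic $\K$-theory of spaces has finite exponent; see Theorem \ref{intro:nil}.

\subsection{}
Let $R$ be an associative ring and $I$ a two-sided ideal with $I^m=0$. We write $\HC$ for cyclic homology over $\Z$, formed with derived tensor products. This is ordinary cyclic homology for rings that are flat over $\Z$. Goodwillie \cite{Go2} showed that the trace induces an isomorphism
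\begin{equation}\label{goodwillie}
\K_n(R,I)\otimes\Q\xrightarrow{\ \sim\ }\HC_{n-1}(R,I)\otimes\Q .
\end{equation}
For $n=1$ this is the logarithm, whose denominators are controlled by $m$. Are the denominators of \eqref{goodwillie} and of its inverse bounded in every degree, independently of the ring?

The known results treat one prime at a time, or torsion rings. Brun \cite{Br} obtained an isomorphism after $p$-completion, in degrees that are small compared with $p/m$. Geisser and Hesselholt \cite{GH} proved that $\K_n(R,I)$ has finite exponent when a prime is nilpotent in $R$; see also Land--Tamme \cite{LT}. Beilinson \cite{Be} and Antieau--Mathew--Morrow--Nikolaus \cite{AMMN} compared $p$-adically continuous relative $\K$-theory with $p$-completed cyclic homology, up to unspecified powers of $p$. After completion at a single prime, a form of Theorem \ref{intro:ideal} without explicit constants can be deduced from these works. To our knowledge, no statement for the integral groups has been available.

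We call two functors $F$, $F'$ to abelian groups \emph{$N$-isogenous} if there are natural maps $u\colon F\to F'$ and $v\colon F'\to F$ such that $vu$ and $uv$ are multiplication by $N$.

\begin{theorem}\label{intro:ideal}
For $n\ge1$ and $m\ge2$ there is an integer $N(n,m)\ge 1$, with no prime factor larger than $mn$, such that $\K_n(R,I)$ and $\HC_{n-1}(R,I)$ are $N(n,m)$-isogenous as functors of pairs $(R,I)$ with $I^m=0$. The map $u\otimes\Q$ is a nonzero integer multiple of \eqref{goodwillie}.
\end{theorem}

For fixed $n$, the $p$-part of our $N(n,m)$ is at most polynomial in $m$. The $p$-part of any valid constant grows at least linearly in $m$; see \S\ref{ss:size}.

Next, let $A\to B$ be a ring homomorphism which maps an ideal $I$ isomorphically onto an ideal of $B$. The birelative groups $\K_n(A,B,I)$ are the obstruction to excision. Corti\~nas \cite{Co} identified them rationally with birelative cyclic homology.

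\begin{theorem}\label{intro:excision}
For $n\ge1$, the functors $\K_n(A,B,I)$ and $\HC_{n-1}(A,B,I)$ are $N$-isogenous for an integer $N$ that depends only on $n$.
\end{theorem}

Finally, let $X$ be a connected pointed space with fundamental group $\Gamma$, and let $\A(X)=\K(\Sph[\Omega X])$ be its Waldhausen $\K$-theory. We write $LX$ for the free loop space, with its action of the circle group $\T$. By $H^\T_*(LB\Gamma,LX)$ we mean the integral homology of the mapping cone of $LX_{h\T}\to (LB\Gamma)_{h\T}$.

\begin{theorem}\label{intro:spaces}
For $n\ge1$, the functors
\[
\pi_n\fib\bigl(\A(X)\to\K(\Z[\Gamma])\bigr)\quad\text{and}\quad H_n^\T(LB\Gamma,LX)
\]
are $N$-isogenous for an integer $N$ that depends only on $n$.
\end{theorem}

The rational version of this is again due to Goodwillie \cite{Go1}, \cite{Go2}. All three constants are given in \S\ref{ss:results}.

\subsection{}
We now turn to Nil-terms. For a connected space $Y$, put
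\[
\NA(Y)=\fib\bigl(\K(\Sph[\Omega Y][t])\xrightarrow{t\mapsto0}\K(\Sph[\Omega Y])\bigr).
\]
The fundamental theorem (\cite{HKVWW}, \cite{Sa}) gives
\begin{equation}\label{BHS}
\A_n(Y\times S^1)\simeq\A_n(Y)\oplus\A_{n-1}(Y)\oplus\NA_n(Y)\oplus\NA_n(Y).
\end{equation}
Grunewald, Klein and Macko \cite{GKM} showed that $\NA_n(Y)$ is either zero or not finitely generated. The case where $Y$ is a point was studied by them and by Hesselholt \cite{He}.

For a finite group $G$, Chinburg, Pappas and Taylor \cite{CPT} proved that the linear Nil groups $\NK_n(\Z[G])$ have finite exponent. If $\pi_1Y=G$, the groups $\NA_n(Y)$ need not be torsion, but one can still ask whether their torsion has finite exponent. The answer turns out to depend on rational invariants of $Y$.

Say that $Y$ has \emph{finite type} if its homotopy groups are finitely generated. Let $S$ be Connes' periodicity operator, that is, the cap product with a generator of $H^2(B\T)$. Set
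\begin{align*}
b_n(Y)&=\dim H_n(LBG,LY;\Q),\\
s_n(Y)&=\operatorname{rank}\bigl(S\colon H^\T_{n+1}(LBG,LY;\Q)\to H^\T_{n-1}(LBG,LY;\Q)\bigr).
\end{align*}
Two abelian groups are \emph{isogenous} if there is a map between them whose kernel and cokernel have finite exponent.

\begin{theorem}\label{intro:nil}
Let $Y$ be a connected space of finite type with finite fundamental group $G$. For $n\ge1$, the group $\NA_n(Y)$ is isogenous to
\[
\bigoplus_{k\ge1}\Bigl(\Z^{b_n(Y)}\oplus(\Z/k)^{s_n(Y)}\Bigr).
\]
In particular, its torsion subgroup has finite exponent if and only if $s_n(Y)=0$.
\end{theorem}

Both cases occur. Let $\mathcal P(-)$ denote the stable smooth pseudoisotopy space.

\begin{corollary}\label{intro:pseudo}
Let $M$ be a compact connected smooth manifold with finite fundamental group, and let $i\ge0$. The torsion subgroup of $\pi_i\mathcal P(M\times S^1)$ has finite exponent if and only if $s_{i+2}(M)=0$. This holds for all $i$ if $M$ is simply connected and formal. It fails for $i=61$ and a simply connected closed manifold $M$ of dimension $64$.
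\end{corollary}

Theorem \ref{thm:vc} gives a criterion for all virtually cyclic fundamental groups. That criterion is in terms of integral homology, and we do not reduce it to a rational one beyond the products $Y\times S^1$. We also do not determine the optimal constants in Theorems \ref{intro:ideal}--\ref{intro:spaces}, or the finite exponent part of $\NA_n(Y)$.

\subsection{}
Here is the idea of the proof of Theorem \ref{intro:ideal}. The powers of $I$ filter $\THH(R)$ by cyclotomic spectra $F^w$, as in \cite{Br}. By the theorem of Dundas--Goodwillie--McCarthy, $\K(R,I)=\TC(F^1)$. In degree $n$ we may replace $F^1$ by the finite quotient $U=F^1/F^{mn}$. Following \cite{AMMN}, we then tensor with $\Z$, which changes homotopy groups only by a bounded amount. Consider the maps
\[
\TC(U\otimes\Z)\longrightarrow(U\otimes\Z)^{h\T}\longleftarrow\Sigma(U\otimes\Z)_{h\T}.
\]
Both have fiber $\Omega(U\otimes\Z)^{t\T}$. The contribution of $F^w/F^{w+1}$ to this Tate spectrum is annihilated by $w$. This is an integral form of Goodwillie's argument with derivations \cite{Go1}. Only finitely many $w$ occur, so we get a bound, and no prime has to be singled out. A simplicial resolution replaces the product of the weights by a power of their least common multiple.

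\subsection{}
Section \ref{s:prelim} collects the results that we quote and lists the constants. Section \ref{s:filtered} studies $\THH$ of filtered rings, and Section \ref{s:compare} proves the comparison theorems. Section \ref{s:A} applies them to $\A$-theory and proves Theorem \ref{intro:nil}. Section \ref{s:S} examines the operator $S$ and proves Corollary \ref{intro:pseudo}.

\section{Preliminaries and statement of results}\label{s:prelim}

\subsection{Definitions and preliminaries}
A ring spectrum is an $\mathbb E_1$-ring, $\K$ is nonconnective $\K$-theory, and $\otimes$ is the smash product. A spectrum is $c$-connective if its homotopy groups vanish below degree $c$. For a functor $E$ and a map $R\to\bar R$ we write $E(R,\bar R)$ for the fiber of $E(R)\to E(\bar R)$, and $E(R,I)$ for $E(R,R/I)$. We write $E(A,B,I)$ for the fiber of $E(A,I)\to E(B,I)$. For a ring spectrum $R$ we set
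\[
\C(R)=(\THH(R)\otimes\Z)_{h\T}=\HC(R\otimes\Z).
\]

\begin{lemma}\label{lem:isog}
Let $\phi\colon F\to F'$ be a natural map whose kernel is annihilated by $a$ and whose cokernel is annihilated by $b$. Then $F$ and $F'$ are $ab$-isogenous.
\end{lemma}

\begin{proof}
For $y\in F'$, choose $x$ with $\phi(x)=by$ and put $\psi(y)=ax$. This does not depend on $x$, so $\psi$ is a natural homomorphism. Both $\psi\phi$ and $\phi\psi$ are multiplication by $ab$.
\end{proof}

Being $N$-isogenous is symmetric, and the constants multiply under composition. If the fiber of a natural map of spectra has $\pi_n$ and $\pi_{n-1}$ annihilated by $a$, then the lemma gives an $a^2$-isogeny on $\pi_n$. Isogenies preserve the property that the torsion subgroup has finite exponent.

We quote the following theorems.

\begin{theorem}[{\cite[\S II.4]{NS}, \cite[Thm.~7.0.0.2]{DGM}}]\label{thm:TC}
\textup{(a)} For a bounded below cyclotomic spectrum $Z$ there is a natural fiber sequence
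\[
\TC(Z)\to Z^{h\T}\xrightarrow{\ \varphi-\mathrm{can}\ }\prod_p(Z^{tC_p})^{h\T}\simeq\prod_p(Z^{t\T})^\wedge_p .
\]
The map $\mathrm{can}$ factors through $Z^{t\T}$, which is the cofiber of the norm $\Sigma Z_{h\T}\to Z^{h\T}$.

\textup{(b)} Let $R\to\bar R$ be a map of connective ring spectra which on $\pi_0$ is surjective with nilpotent kernel. Then the trace $\K(R,\bar R)\to\TC(R,\bar R)$ is an equivalence.
\end{theorem}

For $n\ge1$ put
\[
e_n=\prod_{p\le(n+3)/2}p^{\lceil(n+3)/(2p-2)\rceil+2},\qquad d_n=n!\,e_n .
\]
Both have logarithm $O(n\log n)$.

\begin{theorem}[{\cite[Thm.~2.8]{Ma}}]\label{thm:Mathew}
The identity map of the spectrum $\tau_{[1,n]}\Sph$ is annihilated by $e_n$.
\end{theorem}

Primes $p>(n+3)/2$ do not occur because the first $p$-torsion in $\pi_*\Sph$ is in degree $2p-3$.

\begin{theorem}[{\cite[Main Theorem]{LT}}]\label{thm:LT}
Let $(A,B,I)$ be as in Theorem \ref{intro:excision}. There is a natural connective ring spectrum $D$, with underlying spectrum $A/I\otimes_AB$ and with $\pi_0D=B/I$, such that
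\[
E(A,B,I)\simeq\Omega E(D,\pi_0D)
\]
for every localizing invariant $E$.
\end{theorem}

\begin{theorem}[{\cite[Thms.~1.3.1, 1.4.2]{CPT}}]\label{thm:CPT}
If $G$ is finite, then $\NK_n(\Z[G])$ has finite exponent. If $\Gamma$ is virtually cyclic, then $\K_n(\Z[\Gamma])$ is the direct sum of a finitely generated group and a group of finite exponent.
\end{theorem}

Theorem \ref{thm:CPT} is used only in Section \ref{s:A} and in Corollary \ref{intro:pseudo}.

\subsection{Results with explicit constants}\label{ss:results}
A \emph{filtered ring} is an $\mathbb E_1$-algebra $(F^wR)_{w\ge0}$ in decreasingly filtered spectra. We write $R=F^0R$ and $\bar R=\gr^0R$. We say that it has \emph{width} $m$ if $F^wR$ is $\lfloor w/m\rfloor$-connective for all $w$. There are two basic examples:
\begin{itemize}
\item[i)] the Postnikov filtration $\tau_{\ge w}R$ of a connective ring spectrum, of width $1$;
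\item[ii)] the filtration of a ring by the powers of an ideal with $I^m=0$, of width $m$.
\end{itemize}

\begin{theorem}\label{thm:filtered}
On filtered rings of width $m$, the functors $\K_n(R,\bar R)$ and $\C_{n-1}(R,\bar R)$ are $e_n^2\,((mn-1)!)^4$-isogenous, for every $n\ge1$.
\end{theorem}

\begin{theorem}\label{thm:constants}
Let $n\ge1$.

\textup{(a)} Theorem \ref{intro:ideal} holds with $N(n,m)=e_n^2\,d_n^4\,\lcm(1,\dots,mn)^{4n+2}$.

\textup{(b)} Theorem \ref{intro:excision} holds with $N=e_{n+1}^2\,d_{n+1}^8\,(n!)^4$.

\textup{(c)} On connective ring spectra, the functors
\[
\K_n(R,\pi_0R)\quad\text{and}\quad\pi_{n-1}\fib\bigl(\C(R)\to\HC(\pi_0R)\bigr)
\]
are $e_n^2\,d_n^2\,((n-1)!)^4$-isogenous. Theorem \ref{intro:spaces} holds with this constant.
\end{theorem}

\section{Topological Hochschild homology of filtered rings}\label{s:filtered}

In this section $R$ is a filtered ring of width $m$.

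\subsection{The filtration}
The cyclic bar construction in filtered spectra gives a natural filtration $F^w=F^w\THH(R)$ by spectra with $\T$-action. Its graded pieces $\gr^w$ are the weight $w$ parts of $\THH(\gr^\star R)$. The Frobenius maps lift to compatible equivariant maps $F^w\to(F^{pw})^{tC_p}$. For all of this see \cite[\S3, Appendix A]{AMMN}; the construction goes back to Brun \cite{Br}.

Thus the $F^w$ and their quotients are cyclotomic spectra, and $F^1=\THH(R,\bar R)$. For $w\ge1$ we have $pw\ge w+1$, so the Frobenius maps of $\gr^w$ are naturally null.

The map $\pi_0R\to\pi_0\bar R$ is onto. Its kernel is the image of $\pi_0F^1R$, whose $m$-th power vanishes since $\pi_0F^mR=0$. By Theorem \ref{thm:TC}(b),
\begin{equation}\label{KTC}
\K(R,\bar R)\simeq\TC(F^1).
\end{equation}

\begin{lemma}\label{lem:conn}
The spectrum $F^w$ is $\lfloor w/m\rfloor$-connective.
\end{lemma}

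\begin{proof}
The $q$-simplices of $F^w$ are a colimit of spectra $F^{w_0}R\otimes\dots\otimes F^{w_q}R$ with $\sum w_i\ge w$. Each of these has connectivity at least
\[
\sum_i\lfloor w_i/m\rfloor\ \ge\ \frac{w-(q+1)(m-1)}m .
\]
The $q$-th layer of the skeleton filtration is a retract of the $q$-fold suspension of the $q$-simplices. So its connectivity is at least $(w+q-m+1)/m$. The least integer which is at least $(w-m+1)/m$ is $\lfloor w/m\rfloor$.
\end{proof}

\subsection{The graded pieces}
We use the standard decomposition by powers of $t$,
\begin{equation}\label{THHpoly}
\THH(\Sph[t])\simeq\Sph\oplus\bigoplus_{k\ge1}\Sigma^\infty_+\T/C_k .
\end{equation}

\begin{lemma}\label{lem:retract}
For $w\ge1$, the spectrum $\gr^w$ is a $\T$-equivariant retract of $\gr^w\otimes\Sigma^\infty_+\T/C_w$.
\end{lemma}

\begin{proof}
Let $E=\gr^\star R$, an $\N$-graded ring spectrum. Let $\delta\colon\N\to\N^2$ be the diagonal and $\pr\colon\N^2\to\N$ the first projection. The left Kan extensions $\delta_!$ and $\pr_!$ are symmetric monoidal and preserve colimits, so they commute with $\THH$.

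The bigraded ring $\pr^*E$ is $E\otimes\Sph[t]$, with $t$ in bidegree $(0,1)$. Since $\delta^*\pr^*E=E$, adjunction gives a ring map $\delta_!E\to\pr^*E$. Informally, it sends $a$ to $at^{\deg a}$. Apply $\pr_!$ and compose with the counit $\pr_!\pr^*E\to E$, which sends $t$ to $1$. The result is the identity of $E$, because $\pr\circ\delta$ is the identity.

On $\THH$, the first map sends $\gr^w$ to the summand of bidegree $(w,w)$. By \eqref{THHpoly}, this summand is $\gr^w\otimes\Sigma^\infty_+\T/C_w$.
\end{proof}

Call a spectrum $Z$ \emph{complete} if $Z\to\prod_pZ^\wedge_p$ is an equivalence. Complete spectra are closed under limits and retracts. A spectrum is complete if one nonzero integer annihilates all its homotopy groups.

Below, $T$ is a bounded below spectrum with the trivial cyclotomic structure.

\begin{lemma}\label{lem:tate}
Let $w\ge1$. Then $(\gr^w\otimes T)^{t\T}$ is complete, and $(\gr^w\otimes\Z)^{t\T}$ is annihilated by $w$.
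\end{lemma}

\begin{proof}
Put $Z=\gr^w\otimes T$. The spectrum $Z\otimes\Sigma^\infty_+\T/C_w$ is induced from $C_w$, so its $\T$-Tate construction is $\Sigma Z^{tC_w}$. By Lemma \ref{lem:retract}, $Z^{t\T}$ is a retract of $\Sigma Z^{tC_w}$.

By \cite[Lemma I.2.6]{NS}, $Z^{tC_w}$ is the limit of the spectra $(\tau_{\le j}Z)^{tC_w}$. Each of these is annihilated by a power of $w$, so the limit is complete. If $T=\Z$, then $Z^{tC_w}$ is a module over $\Z^{tC_w}$, and $\pi_0\Z^{tC_w}=\Z/w$.
\end{proof}

\subsection{Topological cyclic homology}

\begin{proposition}\label{prop:TC}
Let $w\ge1$, and let $T$ be $c$-connective. There is a natural equivalence
\[
\TC(\gr^w\otimes T)\simeq\Sigma(\gr^w\otimes T)_{h\T}.
\]
The spectra $\TC(F^w\otimes T)$ and $\TC((F^w/F^v)\otimes T)$, for $v>w$, are $(c+1+\lfloor w/m\rfloor)$-connective.
\end{proposition}

\begin{proof}
The Frobenius maps of $Z=\gr^w\otimes T$ are null, and $Z^{t\T}$ is complete. By Theorem \ref{thm:TC}(a), $\TC(Z)$ is therefore the fiber of $Z^{h\T}\to Z^{t\T}$. This gives the equivalence. The claim for $F^w/F^v$ follows from Lemma \ref{lem:conn} by induction on $v$.

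The connectivity of $F^v\otimes T$ tends to infinity with $v$. So the inverse limit over $v$ of these spectra is zero, and so are the limits of their homotopy fixed points and of their $C_p$-homotopy orbits. By Theorem \ref{thm:TC}(a), $\varprojlim_v\TC(F^v\otimes T)=0$. Hence $\TC(F^w\otimes T)$ is the limit of the tower $\TC((F^w/F^v)\otimes T)$. The homotopy groups of this tower stabilize in each degree, which proves the last claim.
\end{proof}

\section{Comparison with cyclic homology}\label{s:compare}

\subsection{Proof of Theorem \ref{thm:filtered}}\label{ss:zigzag}
Fix $n\ge1$ and put $U=F^1/F^{mn}$. Consider the natural maps
\begin{multline}\label{zigzag}
\K(R,\bar R)\xrightarrow{\ \alpha\ }\TC(U)\xrightarrow{\ \beta\ }\TC(U\otimes\Z)\xrightarrow{\ \gamma\ }(U\otimes\Z)^{h\T}\\
\xleftarrow{\ \nu\ }\Sigma(U\otimes\Z)_{h\T}\xleftarrow{\ \rho\ }\Sigma\,\C(R,\bar R),
\end{multline}
where $\alpha$ comes from \eqref{KTC} and $\nu$ is the norm.

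The fibers of $\alpha$ and $\rho$ are $\TC(F^{mn})$ and $\Sigma(F^{mn}\otimes\Z)_{h\T}$. They are $(n+1)$-connective by Proposition \ref{prop:TC} and Lemma \ref{lem:conn}. So $\alpha$ and $\rho$ are isomorphisms on $\pi_n$.

The fiber of $\beta$ is $\TC(U\otimes\tau_{\ge1}\Sph)$. By Proposition \ref{prop:TC}, it has the same homotopy groups in degrees $\le n$ as $\TC(U\otimes\tau_{[1,n]}\Sph)$. The functor $T\mapsto\TC(U\otimes T)$ is exact, so these groups are annihilated by $e_n$, by Theorem \ref{thm:Mathew}. Thus $\beta$ gives an $e_n^2$-isogeny on $\pi_n$.

By Lemma \ref{lem:tate}, the homotopy groups of $(U\otimes\Z)^{t\T}$ are annihilated by $(mn-1)!$. In particular this spectrum is complete. Theorem \ref{thm:TC}(a) then shows that
\begin{equation}\label{fibers}
\fib(\gamma)\simeq\Omega(U\otimes\Z)^{t\T}\simeq\fib(\nu).
\end{equation}
Each of $\gamma$ and $\nu$ therefore gives a $((mn-1)!)^2$-isogeny on $\pi_n$. Multiplying the constants completes the proof. \qed

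\subsection{Passage to ordinary cyclic homology}
For a discrete ring $R$, let $Q(R)$ be the fiber of the map $\C(R)\to\HC(R)$ induced by $R\otimes\Z\to R$.

\begin{lemma}\label{lem:Q}
For $j\le n$, the group $\pi_jQ(R)$ is annihilated by $d_n$.
\end{lemma}

\begin{proof}
Put $E=\THH(R)_{h\T}$, so that $\C(R)=E\otimes\Z$. There is a fiber sequence
\[
E\otimes\tau_{\ge1}\Sph\to\fib(E\to\HC(R))\to Q(R).
\]
As $E$ is connective, the homotopy groups of the first term in degrees $\le n$ are annihilated by $e_n$.

For the second term, recall that $\HH(R)=\THH(R)\otimes_{\THH(\Z)}\Z$, equivariantly \cite[Lemma 2.5]{BMS}. By B\"okstedt's calculation (see \cite{LM}), the positive homotopy groups of $\THH(\Z)$ are $\Z/i$ in degree $2i-1$ and zero in even degrees. The Postnikov filtration of $\THH(\Z)$ thus gives a filtration of $\fib(E\to\HC(R))$, with increasingly connective terms and with graded pieces
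\[
\Sigma^{2i-1}\,\HC(R)\otimes_\Z\Z/i,\qquad i\ge1 .
\]
The $i$-th piece is annihilated by $i$. Only $i\le(n+1)/2$ contribute in degrees $\le n$, so $n!$ annihilates the homotopy groups of the second term in these degrees.
\end{proof}

\subsection{Proof of Theorem \ref{thm:constants}(b) and (c)}
Apply Theorem \ref{thm:filtered} to the Postnikov filtration. It shows that $\K_n(R,\pi_0R)$ and $\C_{n-1}(R,\pi_0R)$ are $e_n^2((n-1)!)^4$-isogenous. The fiber sequence
\[
\C(R,\pi_0R)\to\fib\bigl(\C(R)\to\HC(\pi_0R)\bigr)\to Q(\pi_0R)
\]
and Lemma \ref{lem:Q} give the first statement of (c).

Now take $R=\Sph[\Omega X]$, so that $\pi_0R=\Z[\Gamma]$. Then $\THH(R)=\Sigma^\infty_+LX$, equivariantly \cite[\S IV.3]{NS}. The map $\C(R)\to\HC(\Z[\Gamma])$ is the map on integral chains induced by $LX_{h\T}\to(LB\Gamma)_{h\T}$. So $\pi_{n-1}$ of its fiber is $H_n^\T(LB\Gamma,LX)$, which finishes (c).

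For (b), apply Theorem \ref{thm:LT} to the localizing invariants $\K$ and $\C$. We get
\[
\K_n(A,B,I)\simeq\K_{n+1}(D,\pi_0D),\qquad\C_{n-1}(A,B,I)\simeq\C_n(D,\pi_0D).
\]
These are $e_{n+1}^2(n!)^4$-isogenous by Theorem \ref{thm:filtered}. The fiber of $\C(A,B,I)\to\HC(A,B,I)$ is $Q(A,B,I)$. In degrees $\le n-1$, each of its homotopy groups is built from four groups $\pi_jQ(-)$ with $j\le n+1$, and so is annihilated by $d_{n+1}^4$. This contributes the factor $d_{n+1}^8$. \qed

\subsection{Proof of Theorem \ref{thm:constants}(a)}
Put $\ell=\lcm(1,\dots,mn)$.

\subsubsection{A resolution}
Consider the forgetful functor from pairs $(R,I)$ with $I^m=0$ to pairs of sets. Its left adjoint sends $(S_0,S_1)$ to
\[
P=\Z\langle S_0\sqcup S_1\rangle/(S_1)^m,\qquad J=(S_1).
\]
Let $(P_\bullet,J_\bullet)\to(R,I)$ be the associated comonad resolution. It is natural in $(R,I)$, and $P_\bullet\to R$ and $J_\bullet\to I$ are weak equivalences.

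Filter each $P_q$ by the powers of $J_q$. The geometric realization is a filtered ring of width $m$, with $F^0=R$ and $\gr^0=R/I$. Let $U$ and $U_q$ be the spectra of \S\ref{ss:zigzag} for this filtered ring and for $P_q$. Since $\THH$ commutes with geometric realizations, $U=|U_\bullet|$. The first statement of Proposition \ref{prop:TC}, applied to the finitely many graded pieces, also gives
\[
\TC(U\otimes\Z)=|\TC(U_\bullet\otimes\Z)|.
\]

The ring $P_q$ is graded by the number of letters from $S_1$, and this grading splits its filtration. So $U_q$ is the direct sum of its graded pieces, as a spectrum with $\T$-action. The splitting is not compatible with the simplicial structure, and we use it only for one $q$ at a time. By Lemma \ref{lem:tate}, it shows that $\ell$ annihilates $(U_q\otimes\Z)^{t\T}$.

\subsubsection{The isogeny}
The source of $\gamma$ and the source of $\nu$ are $1$-connective. We therefore have maps of simplicial spectra
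\[
\TC(U_\bullet\otimes\Z)\to\tau_{\ge1}\bigl((U_\bullet\otimes\Z)^{h\T}\bigr)\leftarrow\Sigma(U_\bullet\otimes\Z)_{h\T}.
\]
In each simplicial degree, the fibers of these maps are connective. Their homotopy groups agree with those of the fibers \eqref{fibers} in positive degrees, and embed in them in degree $0$. So they are all annihilated by $\ell$. By the spectral sequence of a geometric realization, $\pi_j$ of each realized fiber is annihilated by $\ell^{j+1}$. Each realized map thus gives an $\ell^{2n+1}$-isogeny on $\pi_n$.

We use these two maps in place of $\gamma$ and $\nu$ in \eqref{zigzag}. It follows that $\K_n(R,I)$ and $\C_{n-1}(R,I)$ are $e_n^2\ell^{4n+2}$-isogenous. The fiber of $\C(R,I)\to\HC(R,I)$ is $Q(R,I)$, whose homotopy groups in degrees $\le n-1$ are annihilated by $d_n^2$. This contributes the factor $d_n^4$. For $m\ge2$, no prime factor of the resulting constant exceeds $mn$.

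\subsubsection{The rational map}
Goodwillie's isomorphism \eqref{goodwillie} is the trace to $(F^1\otimes\Q)^{h\T}$, followed by the inverse of the norm. Every term of our zigzag maps compatibly to $(U\otimes\Q)^{h\T}$. By Lemma \ref{lem:retract}, $(U\otimes\Q)^{t\T}=0$, so the norm identifies $\pi_n(U\otimes\Q)^{h\T}$ with $\HC_{n-1}(R,I)\otimes\Q$. Hence the zigzag induces \eqref{goodwillie} after tensoring with $\Q$. The map $\psi$ of Lemma \ref{lem:isog} is rationally a nonzero integer multiple of $\phi^{-1}$. So $u\otimes\Q$ is a nonzero integer multiple of \eqref{goodwillie}. \qed

\subsection{The size of the constants}\label{ss:size}
We first record an explicit form of \cite[Thm.~A]{GH}.

\begin{corollary}\label{cor:GH}
Suppose that $I^m=0$, and that $qR=0$ for an integer $q\ge1$. If $N$ is any constant for which Theorem \ref{intro:ideal} holds, then $Nq^{\lceil n/2\rceil}$ annihilates $\K_n(R,I)$.
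\end{corollary}

\begin{proof}
The connective spectrum $\HH(R,I)$ is a module over $\HH(\Z/q)$, so $q$ annihilates its homotopy groups. The group $\HC_{n-1}(R,I)$ is filtered by subquotients of the $\lceil n/2\rceil$ groups $\HH_{n-1-2i}(R,I)$, $0\le 2i\le n-1$. So it is annihilated by $q^{\lceil n/2\rceil}$. Now use $vu=N$.
\end{proof}

Take $R=\F_p[x,t_1^{\pm1},\dots,t_{n-1}^{\pm1}]/(x^m)$ and $I=(x)$. By the Bass--Heller--Swan theorem, $\K_n(R,I)$ contains $\K_1(\F_p[x]/(x^m),(x))$. In this group, the order of $1+x$ is a power of $p$ and is at least $m$. By Corollary \ref{cor:GH}, the $p$-part of any valid constant is at least $m/p^{\lceil n/2\rceil}$. The $p$-part of the constant in Theorem \ref{thm:constants}(a) is at most $e_n^2d_n^4(mn)^{4n+2}$.

\section{Torsion in $\A$-theory}\label{s:A}

\subsection{Free loop spaces}
Let $X$ be a connected space of finite type whose fundamental group $\Gamma$ is virtually cyclic. The components of $LB\Gamma$ are the classifying spaces of the centralizers $Z_\Gamma(g)$, one for each conjugacy class.

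\begin{lemma}\label{lem:loops}
The group $H_n^\T(LB\Gamma,LX)$ is a direct sum of finitely generated groups, indexed by the conjugacy classes of $\Gamma$. If $\pi_iX$ is finite for all $i\ge2$, it has finite exponent.
\end{lemma}

\begin{proof}
Let $\widetilde X$ be the universal cover. The homotopy fiber $L_g$ of $LX\to LB\Gamma$ over $g$ is the space of paths in $\widetilde X$ whose end point is $g$ times their starting point. There is a fibration $\Omega\widetilde X\to L_g\to\widetilde X$, so $L_g$ has finitely generated homology. The group $Z_\Gamma(g)$ is virtually cyclic, hence of type $FP_\infty$. The Serre spectral sequences for $LX\to LB\Gamma$ and for the homotopy orbits give the first claim.

If the higher homotopy groups are finite, then $\widetilde X$ and $\Omega\widetilde X$ have finite reduced homology groups. So the exponent of $\widetilde H_j(L_g)$ is bounded independently of $g$. The same spectral sequences give the second claim.
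\end{proof}

\subsection{Virtually cyclic fundamental groups}

\begin{theorem}\label{thm:vc}
Let $X$ be as above and $n\ge1$. The torsion subgroup of $\A_n(X)$ has finite exponent if and only if that of $H_n^\T(LB\Gamma,LX)$ does. This is the case if $\Gamma$ is finite, or if $\pi_iX$ is finite for all $i\ge2$.
\end{theorem}

\begin{proof}
Let $\Phi=\pi_n\fib(\A(X)\to\K(\Z[\Gamma]))$ and $H=H_n^\T(LB\Gamma,LX)$. Let $u\colon\Phi\to H$ be the isogeny of Theorem \ref{intro:spaces}, and let $\Delta\subset\Phi$ be the image of $\K_{n+1}(\Z[\Gamma])$. We have an exact sequence
\[
0\to\Phi/\Delta\to\A_n(X)\to\K_n(\Z[\Gamma]).
\]
By Theorem \ref{thm:CPT}, the torsion of the last group has finite exponent. So it suffices to consider the torsion of $\Phi/\Delta$.

Again by Theorem \ref{thm:CPT}, $a\Delta$ is finitely generated for some $a\ge1$. The group $\Phi/\Delta$ is isogenous to $\Phi/a\Delta$, and hence to $H/u(a\Delta)$. By Lemma \ref{lem:loops}, $u(a\Delta)$ lies in a finitely generated direct summand of $H$. Dividing by it does not affect whether the torsion has finite exponent. The last sentence of the theorem also follows from Lemma \ref{lem:loops}.
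\end{proof}

\subsection{Proof of Theorem \ref{intro:nil}}
Put $R=\Sph[\Omega Y]$. For a closed subgroup $C\subset\T$, abbreviate $H_j^C(LBG,LY)$ to $H_j^C$. The groups $H^\T_j$ are finitely generated by Lemma \ref{lem:loops}.

\subsubsection{Reduction to homology}
By Theorem \ref{thm:CPT}, $\NA_n(Y)$ is isogenous to $\pi_n$ of the fiber of $\NA(Y)\to\NK(\Z[G])$. This group is the kernel of the split surjection
\[
\K_n(R[t],\Z[G][t])\xrightarrow{t\mapsto0}\K_n(R,\Z[G]).
\]
The isogeny of Theorem \ref{thm:constants}(c) is natural, so it restricts to this kernel. By \eqref{THHpoly},
\[
\C(R[t])\simeq\C(R)\oplus\bigoplus_{k\ge1}(\Sigma^\infty_+LY\otimes\Z)_{hC_k}.
\]
There is a compatible decomposition of $\HC(\Z[G][t])$, with $LBG$ in place of $LY$. We conclude that $\NA_n(Y)$ is isogenous to
\begin{equation}\label{sumk}
\bigoplus_{k\ge1}H_n^{C_k}.
\end{equation}
This step needs the uniformity of Theorem \ref{thm:constants}, since the sum is infinite.

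\subsubsection{The Gysin sequence}
For a $\T$-space $Z$, the map $Z_{hC_k}\to Z_{h\T}$ is a circle bundle. Its Euler class is $k$ times the generator of $H^2(B\T)$. This gives exact sequences
\[
H^\T_{n+1}\xrightarrow{kS}H^\T_{n-1}\to H_n^{C_k}\to H_n^\T .
\]
In particular $H_n^{C_k}$ is finitely generated. Its rank is $b_n(Y)$, because $C_k$ acts through the connected group $\T$ and so acts trivially on homology. Write $H_n^{C_k}\simeq\Z^{b_n(Y)}\oplus T_k$ with $T_k$ finite.

Let $\bar S$ be the map induced by $S$ from $H^\T_{n+1}$ to $H^\T_{n-1}$ modulo torsion. It has $s=s_n(Y)$ nonzero elementary divisors $\delta_1,\dots,\delta_s$. There are maps
\[
T_k\hookleftarrow\coker(kS)_{\rm tors}\twoheadrightarrow\coker(k\bar S)_{\rm tors}\simeq\bigoplus_{i=1}^s\Z/k\delta_i\twoheadrightarrow(\Z/k)^s .
\]
The cokernel of the first embeds in $(H_n^\T)_{\rm tors}$. The kernel of the second is a quotient of $(H_{n-1}^\T)_{\rm tors}$. The kernel of the last is annihilated by $\delta_1\cdots\delta_s$. None of these bounds depends on $k$. So $T_k$ is $N$-isogenous to $(\Z/k)^s$ for one $N$ and all $k$. Summing over $k$ in \eqref{sumk} proves the theorem. \qed

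\section{The periodicity operator}\label{s:S}

It remains to see when $s_n(Y)$ vanishes. The vanishing below is the familiar consequence of Cartan's homotopy formula, as in \cite{Go1}. That $S$ can be nonzero is also known in rational homotopy theory. We include proofs because we need a closed manifold and a specific degree.

\subsection{The model}
Let $Y$ be simply connected of finite type, with minimal Sullivan model $(\Lambda V,d)$. Put $\mathcal L=\Lambda(V\oplus\sigma V)$. Here $\sigma$ is the derivation of degree $-1$ with $\sigma(v)=\sigma v$ and $\sigma^2=0$, and $d$ is extended so that $d\sigma=-\sigma d$. By Vigu\'e-Poirrier and Burghelea \cite{VB}, the algebra
\[
(\mathcal L[z],\ D=d+z\sigma),\qquad\deg z=2,
\]
computes $H^*_\T(LY;\Q)$, with $z$ the generator of $H^2(B\T)$.

Let $\mathcal L^+$ be the augmentation ideal. The group $H^j(\mathcal L^+[z])$ is dual to $H_{j+1}^\T(\mathrm{pt},LY;\Q)$. Therefore
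\begin{equation}\label{sn}
s_n(Y)=\operatorname{rank}\bigl(z\colon H^{n-2}(\mathcal L^+[z])\to H^n(\mathcal L^+[z])\bigr).
\end{equation}

\subsection{Spaces with positive weights}
One says that $Y$ has \emph{positive weights} if $V$ has a second grading by positive integers which is preserved by $d$. Formal spaces have positive weights, by the bigraded model of \cite{HS}.

\begin{proposition}\label{prop:formal}
If $Y$ has positive weights, then $s_n(Y)=0$ for all $n$.
\end{proposition}

\begin{proof}
Give $\sigma v$ the weight of $v$ and give $z$ weight $0$. Let $\theta$ be the derivation which multiplies by the weight. Let $\iota$ be the derivation of degree $1$ with $\iota(v)=\iota(z)=0$ and $\iota(\sigma v)=\theta(v)$. Checking on generators, we find $\sigma\iota+\iota\sigma=\theta$ and $d\iota+\iota d=0$. Hence $D\iota+\iota D=z\theta$. The map $\theta$ is an automorphism of the complex $\mathcal L^+[z]$, so $z$ acts as zero on its cohomology.
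\end{proof}

\subsection{Inflexible manifolds}
Let $M$ be a simply connected closed manifold of dimension $r>0$. Suppose that
\begin{quote}
$(*)$ $V$ is finite dimensional, and every automorphism of $(\Lambda V,d)$ acts on $H^r(\Lambda V)$ by $\pm1$.
\end{quote}
Such models were found by Arkowitz and Lupton \cite{AL}. Crowley and L\"oh \cite[Appendices I and II]{CL} construct a smooth manifold of dimension $64$ which satisfies $(*)$.

\begin{proposition}\label{prop:inflexible}
If $M$ satisfies $(*)$, then $s_{r-1}(M)>0$.
\end{proposition}

\begin{proof}
Let $\omega\in\Lambda V$ be a cocycle representing the top class. Put $\mathcal E=\Lambda V\otimes\sigma V\subset\mathcal L$.

We first show that $\sigma\omega$ is a coboundary in $(\mathcal E,d)$. Choose a chain map $\epsilon\colon\Lambda V\to\Q[-r]$ with $\epsilon(\omega)=1$. By Poincar\'e duality, $\epsilon$ induces a quasi-isomorphism of $\Lambda V$-modules $\Lambda V\to\Hom_\Q(\Lambda V,\Q[-r])$. Since $\mathcal E$ is a semifree module, we get a quasi-isomorphism
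\[
\Hom_{\Lambda V}(\mathcal E,\Lambda V)\to\Hom_\Q(\mathcal E,\Q[-r]).
\]
Suppose that $[\sigma\omega]\neq0$. Then there is a cocycle $\phi\in\Hom_{\Lambda V}(\mathcal E,\Lambda V)$ of degree $1$ with $\epsilon\phi(\sigma\omega)\ne0$. The composite $\phi\sigma$ is a derivation of $\Lambda V$ of degree $0$ which commutes with $d$ and acts nontrivially on $H^r$.

Such derivations form the Lie algebra of the linear algebraic group $\mathrm{Aut}(\Lambda V,d)$ over $\Q$. So the character by which this group acts on $H^r$ is nonconstant on the identity component. Rational points are Zariski dense in a connected linear algebraic group over $\Q$. The character therefore takes infinitely many values on rational points, which contradicts $(*)$.

We may now write $\sigma\omega=dy$ with $y\in\mathcal E$. Then $\sigma y$ is a $D$-cocycle of degree $r-3$, and $Dy=\sigma\omega+z\sigma y$. Hence
\[
z\,[\sigma y]=-[\sigma\omega]\quad\text{in }H^{r-1}(\mathcal L^+[z]).
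\]
By \eqref{sn}, it suffices to show that this class is not zero.

Suppose that $\sigma\omega=Dx$. Then $\omega-zx$ is a $D$-cocycle. Grade $\mathcal L^+[z]$ by the number of factors from $\sigma V$ minus the exponent of $z$. The differential $D$ preserves this grading, so we may assume that $\omega-zx$ lies in the summand of grading zero. This summand is the augmentation ideal of
\[
\bigoplus_{j\ge0}z^j\,\Lambda V\otimes\Lambda^j(\sigma V).
\]
Filter it by word length in $V\oplus\sigma V$. The filtration is finite in each degree, and $d$ raises word length by minimality. The associated graded complex is the reduced de Rham complex of the free algebra $\Lambda V$, which is acyclic by the Poincar\'e lemma. So $\omega-zx$ is a coboundary. Setting $z$ and $\sigma V$ equal to zero, we find that $\omega$ is a coboundary in $\Lambda V$. This is a contradiction.
\end{proof}

\subsection{Proof of Corollary \ref{intro:pseudo}}
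Put $n=i+2$. By the stable parametrized $h$-cobordism theorem \cite{WJR},
\[
\A_n(M\times S^1)\simeq\pi_n\Sigma^\infty_+(M\times S^1)\oplus\pi_i\mathcal P(M\times S^1),
\]
and the first summand is finitely generated. The manifold $M$ has finite type. By Theorem \ref{thm:vc}, the torsion subgroups of $\A_n(M)$ and $\A_{n-1}(M)$ have finite exponent. By \eqref{BHS}, the torsion of $\pi_i\mathcal P(M\times S^1)$ thus has finite exponent if and only if that of $\NA_n(M)$ does. By Theorem \ref{intro:nil}, this means that $s_n(M)=0$. The two remaining statements follow from Proposition \ref{prop:formal}, and from Proposition \ref{prop:inflexible} with $r=64$. \qed

\end{document}
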